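\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,array,float}
\usepackage[margin=1in]{geometry}
\usepackage[small]{caption}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{\textsc{Convex Polyhedra with Disconnected Flip Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Flips are the standard local moves between triangulations of a point set. They are used in
mesh generation, in computing Delaunay triangulations, and in enumeration. In the plane, any
two triangulations of a point set are joined by flips (Lawson, 1972). The same question in
$3$-space was raised around 1990, and its most restricted case, in which the points are the
vertices of a convex polyhedron, was stated in 2001 to have a positive answer. Disconnected
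flip graphs were found in dimension $6$ (Santos, 2000) and dimension $5$ (Santos, 2005).
We show that the answer is negative for convex polyhedra: there are $134$ points in convex and
general position in $\R^3$ whose flip graph is disconnected. With $n$ such points the number
of components can be $2^{\Omega(n)}$, and disconnected examples in convex and general position
exist in every dimension $d\ge3$. The proof is elementary and can be checked by hand.

\medskip
\noindent\textbf{\small Keywords}: triangulation, bistellar flip, convex position, local replacement.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Triangulations and flips.}
A finite set $P\subset\R^d$ is in \emph{general position} if no $d+1$ of its points lie on a
hyperplane, and in \emph{convex position} if each of its points is a vertex of $\conv P$.
A \emph{triangulation} of $P$ is a simplicial complex with vertices in $P$ whose union is
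$\conv P$. We identify a simplex with its vertex set.

Let $P$ be in general position. A set $Z$ of $d+2$ of its points has one affine dependence up
to scaling, and the signs of the coefficients split $Z$ into two parts $Z^+$ and $Z^-$.
Suppose that a triangulation contains the simplices $Z\setminus\{z\}$, $z\in Z^+$. These are
then all of its $d$-simplices that contain $Z^-$. A \emph{flip} replaces them by the simplices
$Z\setminus\{z\}$, $z\in Z^-$. For points in convex position in $\R^3$, this exchanges two
tetrahedra sharing a triangle with three tetrahedra around an edge, or the reverse. The
\emph{flip graph} of $P$ has the triangulations as nodes and the flips as edges; see~\cite{DRS10}.

Whether the flip graph is always connected in $\R^3$ is a question that goes back to
Joe~\cite{Joe89} and to Edelsbrunner, Preparata and West~\cite{EPW90}; it is Problem~28
in~\cite{MO01}. We study it for points in convex position. This is the direct analogue of
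flipping diagonals in a convex polygon.

\paragraph{Results on connected flip graphs.}
Lawson~\cite{La72} proved connectivity in the plane. In every dimension, the \emph{regular}
triangulations, which are the projections of lower convex hulls, lie in a single
component~\cite{GKZ94}. They include the Delaunay triangulation and the \emph{cones}, obtained by
joining one vertex of a simplicial polytope to all facets that miss it. De Loera, Santos and
Urrutia~\cite{DSU99} showed that every triangulation of $n$ points in convex and general position
in $\R^3$ admits at least $n-4$ flips. With interior points there may be only $O(\sqrt n)$
flips~\cite{Sa00a}, so convex position makes a real difference. Khoury~\cite{Kh26} recently proved
connectivity for at most eight points in general position in $\R^3$.
Bespamyatnikh~\cite{Be01} stated that the flip graph is connected for all sets in convex position
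in $\R^3$. Theorem~\ref{thm:main} below refutes that statement.

\paragraph{Results on disconnected flip graphs.}
Santos constructed a triangulation without flips in dimension~$6$~\cite{Sa00b}, disconnected flip
graphs in dimension~$5$~\cite{Sa05}, and an example in general position in
dimension~$6$~\cite{Sa06}. Liu~\cite{Li18} found a zonotope and a product of two simplices with
disconnected flip graphs, of tilings and of triangulations respectively. We know of no published
example of a point set in dimension $3$ or $4$, even with interior points allowed.

\paragraph{Our results.}
Our construction resembles the method of local replacement that Dumitrescu and Mandal~\cite{DM18} used to count
pseudoline arrangements, extending a construction of Matou\v{s}ek~\cite[Sec.~6.2]{Ma02}. They
start from a coarse arrangement with many multiple crossings, and substitute a small simple
arrangement for each crossing, independently of the others. We start from a coarse
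three-dimensional configuration. Wherever $i$ walls of certain fans meet along a ray, we shift
them so that, in cross-section, they form a pinwheel around a small $i$-gon. In~\cite{DM18} the
freedom in the replacements yields many objects. Here it is used to make the replaced pieces hold
one another in place.

\begin{theorem}\label{thm:main}
There is a set of $134$ points in convex and general position in $\R^3$ whose flip graph is
disconnected. It has a triangulation from which no regular triangulation can be reached by flips.
\end{theorem}

Two extensions are proved in Sections~\ref{sec:many} and~\ref{sec:higher} of the Appendix.

\begin{theorem}\label{thm:many}
For every $n\ge4$ there are $n$ points in convex and general position in $\R^3$ whose flip graph
has at least $2^{\lfloor (n-4)/132\rfloor}$ components.
\end{theorem}

\begin{theorem}\label{thm:higher}
For every $d\ge4$ there are $d+132$ points in convex and general position in $\R^d$ whose flip
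graph is disconnected.
\end{theorem}

\paragraph{Outline of the proof.}
Consider a tetrahedron that is very close to a planar convex quadrilateral. A flip can remove it
only if one of its two diagonals lies in exactly three tetrahedra. This is impossible if the
diagonal is also an edge of another tetrahedron that has no third vertex in common with the first.
We construct $162$ flat tetrahedra in which every diagonal is protected in this way by another
member of the family.

The family comes from six boundary points, called hubs. We replace each hub by a small planar
cluster of $17$ points, which creates $27$ flat tetrahedra. These protect all but three of their
own $54$ diagonals. The hubs form a ring, and the three remaining diagonals at each hub are
protected by the two preceding hubs. The main difficulty caused by convex position is that no
interior points are available to complete the family to a triangulation. We therefore exhibit
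a star-shaped triangulated solid that contains the family, and then fill in its dents.

\paragraph{Related work.}
Proving disconnectedness through a set of simplices that no single flip can disturb is the
strategy of Santos~\cite{Sa05} and Liu~\cite{Li18}. A pinwheel of three flat tetrahedra is a form
of Sch\"onhardt's twisted prism~\cite{Sc28}. Our clusters are reciprocal figures in the sense of
Maxwell~\cite{Mx64}, and the cross-sections mentioned above are mixed subdivisions, as in the
Cayley trick~\cite{DRS10}. Filling the dents is Lawson's algorithm on a star-shaped surface;
compare~\cite{GCTH13}.

\paragraph{Notations and formulas used.}
Coordinates are written $(\xi_1,\xi_2,\xi_3)$. A word such as $pqr$ or $pqrs$ denotes an oriented
simplex, which changes sign when two letters are exchanged. A \emph{chain} is a formal sum of
oriented simplices, and
\[ \partial(pqrs)=qrs-prs+pqs-pqr. \]
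The tetrahedron $pqrs$ is \emph{positive} if $\det(q-p,r-p,s-p)>0$. The triangle $pqr$ is
\emph{outward} if $\det(p,q,r)>0$. We use two standard facts about degrees. If a chain of
tetrahedra has zero boundary, then it covers a generic point zero times, counted with signs. If a
sum of outward triangles has zero boundary, then all generic rays from the origin meet the same
number of its triangles; we call this number its \emph{degree}.

\section{Preliminary constructions}\label{sec:prelim}

\paragraph{Locked families.}
A \emph{sliver} is a tetrahedron with two marked opposite edges $pr$ and $qs$, its
\emph{diagonals}. A fifth point $x$ is \emph{harmless} for the sliver if the diagonals appear to
cross when seen from $x$, that is, if
\begin{equation}\label{eq:harmless}
\alpha_1(p-x)+\alpha_2(r-x)=\alpha_3(q-x)+\alpha_4(s-x)
\quad\text{for some } \alpha_1,\dots,\alpha_4>0 .
\end{equation}
This condition is invariant under affine maps, and under rescaling the four vectors by positive
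factors. If the vectors span $\R^3$, their linear relation is unique up to scaling, and so the
condition survives small perturbations. In particular, it holds for any five points sufficiently
close to the vertices of a planar convex quadrilateral and a point off its plane.

A family of slivers with vertices in $P$ is \emph{locked} in $P$ if each member $S$ satisfies the
following.
\begin{itemize}\itemsep 1pt
\item[(L1)] Every point of $P\setminus S$ is harmless for $S$.
\item[(L2)] For each diagonal $e$ of $S$, some member $S'$ has exactly the two ends of $e$ in
common with $S$.
\end{itemize}

\begin{lemma}\label{lem:lock}
Let $P\subset\R^3$ be in general position. If a triangulation of $P$ contains a locked family,
then so does every triangulation in its component of the flip graph.
\end{lemma}

\begin{proof}
Suppose that a flip on $Z=S\cup\{x\}$ removes a member $S$, so that $x\in Z^+$. By (L1), the two
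diagonals of $S$ lie in different parts of $Z$. Hence $Z^-$ is a diagonal $e$. The sliver $S'$
from (L2) contains $Z^-$, so it is a subset of $Z$. But $|S\cup S'|=6$ and $|Z|=5$.
\end{proof}

\paragraph{From chains to triangulations.}
The next lemma reduces the construction of a triangulation to checking signs.

\begin{lemma}\label{lem:fill}
Let $P\subset\R^3$ be in convex and general position, with the origin in the interior of
$\conv P$. Let $C$ be a sum of positive tetrahedra whose vertices together make up $P$. If
$\partial C$ is a sum of outward triangles and has degree $1$, then the tetrahedra of $C$ belong
to a triangulation of $P$.
\end{lemma}

\begin{proof}
Joining the triangles of $\partial C$ to the origin gives positive tetrahedra that tile a
star-shaped solid $B$. Their sum has the same boundary as $C$. Hence the tetrahedra of $C$ also
tile $B$, and in particular they have disjoint interiors.

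Each edge $pq$ of a triangle $pqr$ of $\partial C$ lies in a second triangle $qps$ of
$\partial C$. Suppose that this edge is reflex, that is, $pqrs$ is positive. Write
$s=\alpha p+\beta q+\gamma r$. Then $\gamma<0$ since $qps$ is outward, and
$\alpha+\beta+\gamma>1$ since the plane of $pqr$ separates $s$ from the origin. If $\alpha\le0$, then
\[ \beta q=s+|\alpha|\,p+|\gamma|\,r \qquad\text{and}\qquad \beta>1+|\alpha|+|\gamma|, \]
so $q$ is interior to $\conv P$. This contradicts convex position. Thus $\alpha>0$, and similarly
$\beta>0$. Adding $pqrs$ to $C$ replaces $pqr+qps$ by $qrs+psr$ in $\partial C$. The new triangles
have determinants $\alpha\det(p,q,r)$ and $\beta\det(p,q,r)$, so they are outward. The degree does
not change, because $pqrs$ misses the origin.

The new chain satisfies the same hypotheses, so we can repeat this step. No tetrahedron is added
twice, and so we eventually have no reflex edge. The gauge function of $B$ is then convex across
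every wall between its linear pieces. It is therefore convex along every generic line, and $B$ is
convex. Hence $B=\conv P$.

It remains to see that the tiling is face to face. If two of its tetrahedra did not meet in a
common face, they would contain the two parts $Z^+$ and $Z^-$ of a minimal affinely dependent set.
A plane weakly separating the two tetrahedra would contain all of $Z^+\cup Z^-$, which is
impossible in general position.
\end{proof}

\paragraph{Hubs.}
Let $V\subset\R^3$ be finite. A \emph{hub} is a point $v\in V$ together with the following data.
Indices $i$ are taken modulo $3$.
\begin{itemize}\itemsep 1pt
\item[(H1)] A plane $H$ that contains $v$ and three more points $u_1,u_2,u_3\in V$, the
\emph{tails}, and has the rest of $V$ strictly on one side. We use Cartesian \emph{hub
coordinates} in which $v=0$, $H=\{\xi_3=0\}$, and this side is $\xi_3>0$. For $p$ on this side, let
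$\bar p=(\xi_1/\xi_3,\xi_2/\xi_3)$ be its central projection. We identify $H$ with $\R^2$.
\item[(H2)] A triangulation $T$ of a counterclockwise triangle $\bar w_1\bar w_2\bar w_3$, the
\emph{tent}, whose vertices are projections of points of $V\setminus H$. It is \emph{stacked}:
it arises by repeatedly splitting a triangle into three at an interior point. The points $w_i$
are the \emph{corners}.
\item[(H3)] Numbers $\lambda_i,\mu_i>0$ with $u_i=\lambda_iw_{i+1}-\mu_iw_i$ and
$\kappa_i:=1+\mu_i-\lambda_i>0$.
\end{itemize}
By (H3), the points $v,w_i,w_{i+1},u_i$ form a convex quadrilateral in this order, with affine
dependence $\kappa_iv+\lambda_iw_{i+1}=u_i+\mu_iw_i$. Since $u_i\in H$, it is a positive multiple
of $\bar w_{i+1}-\bar w_i$. The \emph{critical plane} of an edge $pq$ of $T$ is the plane through
$v$, $p$ and $q$. We also write $T$ for the chain of all triangles $pqr$ such that
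$\bar p\bar q\bar r$ is a counterclockwise triangle of the tent.

Until the end of this section, orientations refer to hub coordinates. For $d\in H$ we have
\begin{equation}\label{eq:det}
\det(p,d,q)=\xi_3(p)\,\xi_3(q)\,\det(d,\bar q-\bar p).
\end{equation}

\paragraph{Warm-up: a pinwheel with $3$ slivers.}
Suppose that the tent is a single triangle. Let $n_i\in H$ be the unit vector perpendicular to
$u_i$ and pointing to its right. Move each $u_i$ slightly in the direction $n_i$.
By~\eqref{eq:det}, the three quadrilaterals become positive tetrahedra $v\,w_iu_iw_{i+1}$. The
diagonal $vw_{i+1}$ of each is an edge of the next one, as (L2) requires. The other three
diagonals $w_iu_i$ need protection from elsewhere. We now show that a larger tent supplies more
slivers, while the number of unprotected diagonals stays three.

\paragraph{Local replacement at a hub.}
Since $T$ is stacked, there is a function $\varphi$ that is affine on each triangle of $T$ and
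strictly convex across each interior edge: lower each new vertex slightly when it is inserted.
Choose the values of $\varphi$ at the vertices generically, and subtract an affine function so
that $\varphi$ vanishes at the corners. For a triangle $\sigma$ of $T$, let $\gamma_\sigma\in H$
be the gradient of $\varphi$ on $\sigma$, turned counterclockwise by $90^\circ$. Scale $\varphi$
so that $\kappa_i|\gamma_\sigma|<1$ for all $i$ and $\sigma$. Let $\sigma$ lie to the left of a
directed edge $pq$. Then the following hold.
\begin{itemize}\itemsep 1pt
\item[(R1)] If a triangle $\tau$ lies to the right of $pq$, then $\gamma_\tau-\gamma_\sigma$ is a
positive multiple of $\bar q-\bar p$. This is the strict convexity of $\varphi$.
\item[(R2)] If $pq=w_iw_{i+1}$, then $\gamma_\sigma$ is parallel to $u_i$, since $\varphi$
vanishes on this edge.
\item[(R3)] If $pq$ is not an edge of the triangle $\rho$, then $\gamma_\rho-\gamma_\sigma$ is not
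a multiple of $\bar q-\bar p$. Otherwise the affine extension $\varphi_\rho$ of $\varphi|_\rho$
would satisfy $\varphi_\rho(\bar q)-\varphi_\rho(\bar p)=\varphi(\bar q)-\varphi(\bar p)$. Since
$p$ or $q$ is not a vertex of $\rho$, this is a nontrivial linear condition on the values of
$\varphi$. It is unaffected by our normalizations, and it fails for generic values.
\end{itemize}

Let $\theta,\eps>0$, and let $R_\theta$ be the clockwise rotation of $H$ by $\theta$. Delete $v$,
add one \emph{new point} for each triangle $\sigma$ of $T$, and move the tails:
\[ c_\sigma=\eps R_\theta\gamma_\sigma, \qquad u_i'=u_i+\eps\theta\, n_i . \]
All these points lie in $H$. Regard the outside of the edge $w_iw_{i+1}$ as an extra face $\tau_i$,
and put $c_{\tau_i}=u_i'$. For a vertex $p$ of $T$, let $D_p$ be the polygon formed by the points
$c_\sigma$, where $\sigma$ runs counterclockwise through the faces at $p$. For $p=w_i$, this
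list starts with $u_i'$ and ends with $u_{i-1}'$. We split $D_p$ into a fan of triangles from one
vertex, and regard it as a chain. Define
\begin{equation}\label{eq:block}
G=\sum_{\sigma}c_\sigma\,\sigma\;+\;\sum_{pq}c_\sigma\,p\,c_\tau\,q\;+\;\sum_pD_p\,p .
\end{equation}
The three sums run over the triangles, edges and vertices of $T$. In the second one, $\sigma$ and
$\tau$ are the faces to the left and right of $pq$; reversing the edge gives the same term. The
terms of the second sum are the \emph{slivers of the hub}, with diagonals $c_\sigma q$ and $c_\tau p$.

In Section~\ref{sec:six}, some tent vertices will be tails of other hubs. We therefore allow the
vertices of $T$ other than the corners to be displaced by amounts that tend to $0$ with $\eps$.

\begin{lemma}\label{lem:block}
For each edge of $T$, fix a compact set disjoint from its critical plane. If $\theta$ is small
enough, and $\eps$ is small enough in terms of $\theta$, then:
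\begin{itemize}\itemsep 1pt
\item[\rm(a)] The polygons $D_p$ are convex and counterclockwise, and all tetrahedra of $G$ are
positive.
\item[\rm(b)] $\partial G=T+E-\sum_pD_p$, where
$E=\sum_i\,(w_i\,u_i'\,w_{i+1}+w_i\,u_{i-1}'\,u_i')$.
\item[\rm(c)] For each sliver, all points of the compact set of its edge are harmless, and so are
all new points other than its own vertices.
\item[\rm(d)] Every diagonal other than the three edges $w_iu_i'$ satisfies {\rm(L2)} within the
slivers of the hub.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The side of $D_p$ that corresponds to the edge $pq$ runs from $c_\tau$ to $c_\sigma$. By (R1)
and (H3), its direction tends to that of $\bar p-\bar q$ as $\eps\to0$ and then $\theta\to0$.
So consecutive sides turn left by approximately the angles of the triangles of $T$ at $p$. These
angles add up to $2\pi$ at an interior vertex, and to less than $\pi$ at a corner, where one more
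side closes the polygon. In both cases $D_p$ is strictly convex and counterclockwise. Since
$\xi_3(p)>0$, the terms of $D_p\,p$ are positive. The term $c_\sigma\sigma$ tends to the positive
tetrahedron $v\sigma$.

For an interior edge $pq$, the determinant of the sliver divided by $\eps$ tends to
$\det(p,R_\theta(\gamma_\tau-\gamma_\sigma),q)$. This is positive by (R1) and~\eqref{eq:det}.

For the edge $w_iw_{i+1}$, let $h$ be the linear function that vanishes on the critical plane and
has $h(n_i)=1$. Apply the linear map that fixes this plane pointwise and sends $n_i$ to
$n_i/\eps$. It preserves orientation. The corners $w_i,w_{i+1}$ stay fixed, and as $\eps\to0$ the
images of the other relevant points converge:
\begin{equation}\label{eq:stretch}
u_i'\ \longrightarrow\ u_i+\theta n_i, \qquad
c_\rho\ \longrightarrow\ h(R_\theta\gamma_\rho)\,n_i \quad\text{for each triangle $\rho$ of $T$}.
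\end{equation}
By (H3), the determinant of the image of the sliver tends to
\[ \bigl(\theta-\kappa_i\,h(R_\theta\gamma_\sigma)\bigr)\det(w_i,n_i,w_{i+1}). \]
The second factor is positive by~\eqref{eq:det}. So is the first, since
$\kappa_i|h(R_\theta\gamma_\sigma)|=\kappa_i|\gamma_\sigma|\sin\theta<\theta$ by (R2).

\smallskip
(b) The three kinds of terms have the boundaries
\begin{align*}
\partial(c_\sigma\sigma)&=\sigma-c_\sigma\,\partial\sigma,\\
\partial(c_\sigma p\,c_\tau q)&=c_\sigma pq+c_\tau qp+c_\sigma c_\tau p+c_\tau c_\sigma q,\\
\partial(D_p\,p)&=(\partial D_p)\,p-D_p .
\end{align*}
The terms $c_\sigma pq$ and $c_\tau qp$ cancel against the first line, except for the three terms
$u_i'w_{i+1}w_i$ of the extra faces. The chain $\partial D_p$ consists of one side $c_\tau c_\sigma$
for each edge $pq$ leaving $p$, together with $u_{i-1}'u_i'$ if $p=w_i$. So the last two terms of
the second line cancel against the third line, which leaves $u_{i-1}'u_i'w_i$ and $-D_p$.

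\smallskip
(c) First let $pq$ be an interior edge. By (R1), $\gamma_\tau-\gamma_\sigma=\lambda q-\mu p$ with
$\lambda,\mu>0$. Let $x$ lie in the compact set. Then $p,q,x$ form a basis, and for small $\theta$
and $\eps$ we can write
\[ R_\theta(\gamma_\tau-\gamma_\sigma)=\lambda'(q-c_\sigma)-\mu'(p-c_\sigma)+\nu(x-c_\sigma), \]
with $(\lambda',\mu',\nu)$ close to $(\lambda,\mu,0)$, uniformly in $x$. Multiplying by $\eps$ gives
\[ (c_\tau-x)+\eps\mu'(p-x)=\bigl(1-\eps(\lambda'-\mu'+\nu)\bigr)(c_\sigma-x)+\eps\lambda'(q-x), \]
which has the form~\eqref{eq:harmless}. Now let $x=c_\rho$ with $\rho\ne\sigma,\tau$. As
$\eps,\theta\to0$, the vectors $(c_\sigma-x)/\eps$, $(c_\tau-x)/\eps$, $p-x$, $q-x$ tend to
$\gamma_\sigma-\gamma_\rho$, $\gamma_\tau-\gamma_\rho$, $p$, $q$. These span $\R^3$ by (R3), and
\[ (\gamma_\tau-\gamma_\rho)+\mu p=(\gamma_\sigma-\gamma_\rho)+\lambda q . \]
Hence $x$ is harmless.

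Next consider the edge $w_iw_{i+1}$. Its sliver tends to the convex quadrilateral
$v,w_i,w_{i+1},u_i$, so the points of the compact set are harmless. For $x=c_\rho$ with
$\rho\ne\sigma$, use the limit~\eqref{eq:stretch}. At $\theta=0$ it consists of the same
quadrilateral and the point $h(\gamma_\rho)n_i$, which is off the critical plane by (R2) and (R3).
So $x$ is harmless here too.

\smallskip
(d) Such a diagonal has the form $c_\sigma q$, where $\sigma=pqr$ is a triangle of $T$, and it
belongs to the sliver of $pq$. The faces across $pq$ and $qr$ are different. So the slivers of $pq$
and $qr$ have exactly the vertices $c_\sigma$ and $q$ in common.
\end{proof}

\section{Construction with $6$ hubs}\label{sec:six}

We now prove Theorem~\ref{thm:main}. Let $g(\xi_1,\xi_2,\xi_3)=(-\xi_3,-\xi_1,-\xi_2)$. This
isometry reverses orientation, and $g^3$ is minus the identity. For a small $\delta>0$, put
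\begin{gather*}
a_0=(34,-4,4),\qquad b_0=(30,0,0),\qquad v_0=(32,-2,1),\qquad N=(12,12,12),\\
x_0=v_0+\delta\,(16,-32,0),\quad y_0=v_0+\delta\,(47,-32,62),\quad z_0=v_0+\delta\,(-31,31,-31).
\end{gather*}
Write $a_k=g^ka_0$, with $k$ taken modulo $6$, and likewise for the letters $b,v,x,y,z$. Note that
$gN=-N$. Let $V$ consist of these $36$ points and $\pm N$. We show that $v_0$ is a hub with
\[ (w_1,w_2,w_3)=(b_0,b_5,a_0), \qquad (u_1,u_2,u_3)=(x_0,y_0,z_0). \]
Applying $g^k$ then makes each $v_k$ a hub.

\begin{table}[H]
\centering
\begin{tabular}{|c|c||r|r|}\hline
$p$ & coordinates & $2\xi_1+\xi_2-\xi_3$ & $11\xi_1+7\xi_2-9\xi_3$\\ \hline\hline
$a_0$ & $(34,-4,4)$ & $60$ & $310$\\ \hline
$a_1$ & $(-4,-34,4)$ & $-46$ & $-318$\\ \hline
$a_2$ & $(-4,4,34)$ & $-38$ & $-322$\\ \hline
$b_0$ & $(30,0,0)$ & $60$ & $330$\\ \hline
$b_1$ & $(0,-30,0)$ & $-30$ & $-210$\\ \hline
$b_2$ & $(0,0,30)$ & $-30$ & $-270$\\ \hline
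$v_0$ & $(32,-2,1)$ & $61$ & $329$\\ \hline
$v_1$ & $(-1,-32,2)$ & $-36$ & $-253$\\ \hline
$v_2$ & $(-2,1,32)$ & $-35$ & $-303$\\ \hline
$N$ & $(12,12,12)$ & $24$ & $108$\\ \hline
\end{tabular}
\caption{Ten points and two linear functions. Adding $3$ to an index negates the point.}
\label{tab:points}
\end{table}

\paragraph{Supporting planes and tails.}
By Table~\ref{tab:points}, for small $\delta$ the plane $2\xi_1+\xi_2-\xi_3=61$ contains
$v_0,x_0,y_0,z_0$, and has the origin and the rest of $V$ strictly on one side. This is (H1).
Also, $a_0$, $b_0$ and $N$ are the unique maximizers on $V$ of $\xi_1$, $11\xi_1+7\xi_2-9\xi_3$ and
$\xi_1+\xi_2+\xi_3$, respectively.

Write $\hat p=p-v_0$. Then $\hat b_0=(-2,2,-1)$, $\hat b_5=(-32,2,-31)$, $\hat a_0=(2,-2,3)$, and
\[ \hat x_0=\frac{8\delta}{15}\,(\hat b_5-31\hat b_0),\qquad
   \hat y_0=\frac{\delta}{2}\,(31\hat a_0-\hat b_5),\qquad
   \hat z_0=\frac{31\delta}{4}\,(\hat b_0-\hat a_0). \]
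This gives (H3) for small $\delta$. Since $\det(\hat b_0,\hat b_5,\hat a_0)=120$, the hub
coordinates at $v_k$ have orientation $(-1)^k$.

\paragraph{The tent.}
Table~\ref{tab:tent} lists the images of some vectors $\hat p$ under the invertible linear map
\[ M(\xi_1,\xi_2,\xi_3)=(-2\xi_1-\xi_2+2\xi_3,\ -2\xi_1+\xi_2+2\xi_3,\ -\xi_1-\xi_2). \]

\begin{table}[H]
\centering
\begin{tabular}{|c||c|c|c|c|c|}\hline
$p$ & $a_0$ & $b_0$ & $b_5$ & $b_1$ & $v_1$\\ \hline
$M\hat p$ & $(4,0,0)$ & $(0,4,0)$ & $(0,4,30)$ & $(90,34,60)$ & $(98,38,63)$\\ \hline\hline
$p$ & $a_1$ & $b_2$ & $N$ & $a_2$ & $v_2$\\ \hline
$M\hat p$ & $(110,46,68)$ & $(120,124,30)$ & $(48,76,6)$ & $(132,144,30)$ & $(127,133,31)$\\ \hline
\end{tabular}
\caption{The view from $v_0$.}
\label{tab:tent}
\end{table}

Consider the ratios of the first and of the second coordinate of $M\hat p$ to the third. Both
increase strictly along $b_5,b_1,v_1,a_1,b_2,N$. The points $x_1,y_1$ tend to $v_1$ as
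$\delta\to0$, and $M(y_1-x_1)=31\delta\,(5,3,3)$, where $5/3>98/63$ and $3/3>38/63$. So for small
$\delta$, both ratios increase strictly along
\begin{equation}\label{eq:path}
b_5,\ b_1,\ x_1,\ y_1,\ a_1,\ b_2,\ N .
\end{equation}
This says that, as seen from $v_0$, each term of~\eqref{eq:path} after the first lies inside the
triangle formed by $a_0$, $b_0$ and the preceding term. Furthermore,
\[ 64\,\hat a_2=42\,\hat a_0+25\,\hat N+59\,\hat b_2, \qquad
   300\,\hat v_2=6\,\hat a_0+73\,\hat a_2+237\,\hat b_2 . \]
Thus $a_2$ is seen inside $a_0Nb_2$, and $z_2$, which is close to $v_2$, is seen inside $a_0a_2b_2$.
Inserting $b_1,x_1,y_1,a_1,b_2,N,a_2,z_2$ into $a_0b_0b_5$ in this order gives a stacked tent with
$17$ triangles and $27$ edges:
\begin{equation}\label{eq:tent}
\begin{split}
T_0={}&b_0b_5b_1+b_0b_1x_1+b_0x_1y_1+b_0y_1a_1+b_0a_1b_2+b_0b_2N\\
&+a_0b_1b_5+a_0x_1b_1+a_0y_1x_1+a_0a_1y_1+a_0b_2a_1+a_0b_0N\\
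&+a_2Nb_2+a_0Na_2+z_2a_2b_2+a_0z_2b_2+a_0a_2z_2 .
\end{split}
\end{equation}
This is (H2). From now on the tails keep their names after they are moved. The chain $E$ of
Lemma~\ref{lem:block} at the hub $v_0$ is
\begin{equation}\label{eq:E}
E_0=b_0x_0b_5+b_5y_0a_0+a_0z_0b_0+b_0z_0x_0+b_5x_0y_0+a_0y_0z_0 .
\end{equation}

\paragraph{Fitting the hubs together.}
Let $g$ act on the names of the points, and write $\langle t\rangle=\sum_{k=0}^5(-1)^kg^kt$ for a
chain $t$. Then $\langle gt\rangle=-\langle t\rangle$. Twelve of the $23$ terms of
$\langle T_0+E_0\rangle$ cancel in pairs, because
\begin{align*}
b_0b_1x_1&=g(b_0x_0b_5), & b_0x_1y_1&=g(b_5x_0y_0), & a_2Nb_2&=-g^2(a_0b_0N),\\
b_0y_1a_1&=g(b_5y_0a_0), & b_0a_1b_2&=g(a_0b_1b_5), & z_2a_2b_2&=-g^2(a_0z_0b_0).
\end{align*}
Split the regular octahedron with vertices $b_0,\dots,b_5$ into four tetrahedra around $b_0b_3$.
Attach the tetrahedra $\{b_0,b_2,b_4,N\}$ and $\{b_1,b_3,b_5,-N\}$, which lie outside it. Let $C_0$
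be the sum of these six tetrahedra, oriented positively. Then
$\partial C_0=-\langle b_0b_5b_1+b_0b_2N\rangle$, which cancels two more terms. Hence
\begin{equation}\label{eq:F}
\partial C_0+\langle T_0+E_0\rangle=\langle F\rangle,
\end{equation}
where $F$ is the sum of the nine triangles in Table~\ref{tab:outward}. The table shows that, for
small $\delta$, the chain $\langle F\rangle$ is a sum of outward triangles.

\begin{table}[H]
\centering
\begin{tabular}{|c|r||c|r||c|r|}\hline
$pqr$ & $\det(p,q,r)$ & $pqr$ & $\det(p,q,r)$ & $pqr$ & $\det(p,q,r)$\\ \hline\hline
$a_0x_1b_1$ & $2160$ & $a_0Na_2$ & $14448$ & $a_0y_1x_1$ & $5208\,\delta$\\ \hline
$a_0a_1y_1$ & $2400$ & $a_0z_2b_2$ & $780$ & $b_0z_0x_0$ & $30\,\delta$\\ \hline
$a_0b_2a_1$ & $35160$ & $a_0a_2z_2$ & $2972$ & $a_0y_0z_0$ & $30\,\delta$\\ \hline
\end{tabular}
\caption{The triangles of $F$, and the leading terms of their determinants as $\delta\to0$.}
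\label{tab:outward}
\end{table}

\paragraph{Removing accidental coplanarities.}
Fix a small $\delta$. Treat the following as free parameters: the $20$ points of $V$ that are not
tails, the direction of the plane $H$ at each hub, and the position of each tail $u_i$ on the line
in which $H$ meets the plane of $v,w_i,w_{i+1}$. All the properties above survive small changes of
these parameters; equation~\eqref{eq:F} is an identity between names. We claim that, for a generic
choice, the only coplanar quadruples in $V$ are the sets $\{v,u_1,u_2,u_3\}$ and
$\{v,w_i,w_{i+1},u_i\}$ at the six hubs.

The determinant of a quadruple is a rational function of the parameters, so it suffices to show
that it is not identically zero in the other cases. If the quadruple contains all three tails of
a hub, this follows from (H1). Otherwise its tails can be moved independently within their planes
$vw_iw_{i+1}$, because $H$ can be chosen through $v$ and any two tails. If the determinant vanished
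identically, it would still vanish after replacing each tail $u_i$ by any of $v,w_i,w_{i+1}$.
Different tails give different triples. By Hall's theorem, we can therefore obtain four distinct
free points in this way, unless the quadruple consists of one tail and its own triple. This proves
the claim, and we fix such a generic choice.

\paragraph{The point set and its triangulation.}
For each edge of each tent, choose small closed balls around the points of $V$ that are off its
critical plane, so that the balls miss this plane. Their union is the compact set of the edge.
Apply Lemma~\ref{lem:block} at all six hubs, with the same $\theta$ and $\eps$. This is allowed
because no corner is a tail. We obtain chains $G_0,\dots,G_5$ and a set $P$ of
\[ 38-6+6\cdot17=134 \]
points. By Lemma~\ref{lem:block}(a), the chain
\[ C=C_0+\sum_{k=0}^5(-1)^kG_k \]
is a sum of positive tetrahedra, and it uses every point of $P$. By Lemma~\ref{lem:block}(b)
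and~\eqref{eq:F}, its boundary consists of $\langle F\rangle$ and the triangles of the chains
$-(-1)^kD_p$ at the hubs $v_k$. The latter are outward too, since the origin lies on the same side
of $H$ as $p$.

To find the degree of $\partial C$, take a generic ray close to the direction of $N$. Up to a power
of $g$, every triangle of $\partial C$ that avoids $\pm N$ has all its vertices near the points
$a_0,a_4,a_5,b_0,v_0$. The function $\xi_1-\xi_3$ takes the values $30,8,38,30,31$ at these points
and vanishes at $\pm N$. So the ray misses all such triangles. It also misses the three triangles at
$-N$, on which $\xi_1+\xi_2+\xi_3<0$. As seen from the origin, the three triangles at $N$ subdivide
the triangle $a_0a_2a_4$, and the ray meets exactly one of them. Hence the degree is $1$.

The $6\cdot27=162$ slivers of the hubs form a locked family. Indeed, by the claim above, a point
of $P$ outside a given sliver is either a new point of the same hub or lies in the compact set of
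that sliver. So (L1) follows from Lemma~\ref{lem:block}(c). By Lemma~\ref{lem:block}(d), condition
(L2) has to be checked only for the diagonals
\[ b_kx_k,\qquad b_{k-1}y_k,\qquad a_kz_k \]
at the hub $v_k$. By~\eqref{eq:tent}, the first two are interior edges of the tent of $v_{k-1}$,
and the third is an interior edge of the tent of $v_{k-2}$. In each case the sliver of that edge
consists of the diagonal and two new points of the other hub. This proves (L2).

Every point of $P$ lies on the boundary of $K=\conv P$: the points $a_k,b_k,\pm N$ are still
vertices, and the others lie in the six supporting planes $H$. Let $\|\cdot\|_K$ be the gauge of
$K$. For small $\eta>0$, replace each $p\in P$ by $p/(1+\eta|p|)$. The new points lie on the boundary
of the strictly convex body $\{\xi:\|\xi\|_K+\eta|\xi|\le1\}$, so they are in convex position.
A further small perturbation puts them in general position as well. Positivity, outwardness, the
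degree and condition (L1) survive both steps.

By Lemma~\ref{lem:fill}, the locked family belongs to a triangulation $\T$ of $P$. By
Lemma~\ref{lem:lock}, it belongs to every triangulation in the component of $\T$. The family has
two members with no common vertex, for instance the slivers of the edges $b_1x_1$ and $a_2z_2$ of
$T_0$. So this component contains no cone, and the flip graph is disconnected. Cones are regular,
and all regular triangulations lie in one component~\cite{GKZ94}. Thus the component of $\T$
contains no regular triangulation, and Theorem~\ref{thm:main} follows. \qed

\section{Conclusion}\label{sec:conclusion}

Local replacement at six points of a small polyhedron produces tetrahedra that no sequence of
flips can remove. Consequently, a search based on flips can miss triangulations of a convex
polyhedron, and no rule for choosing flips always leads to the Delaunay triangulation. We end with
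three questions.

\begin{enumerate}\itemsep 1pt
\item What is the least number of points in convex and general position in $\R^3$ with a
disconnected flip graph? By~\cite{Kh26} and Theorem~\ref{thm:main}, it lies between $9$ and $134$.
\item Is the flip graph connected when the points lie on a sphere? Our construction uses a convex
surface that is far from round near the hubs.
\item Can the number of components for $n$ points in convex position in $\R^3$ grow faster than
exponentially in $n$?
\end{enumerate}

\appendix

\section{Construction with many components}\label{sec:many}

We keep the generic set $V$ of Section~\ref{sec:six}. The compact sets in Lemma~\ref{lem:block}
can be enlarged, which gives the following.
\begin{quote}
$(*)$ If $X$ is a compact set that misses all $162$ critical planes, then $P$ can be chosen so
that every point of $X$ is harmless for every sliver, and every point of $P$ is as close to $V$ as
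we wish.
\end{quote}
A point is harmless for a tetrahedron exactly when its barycentric coordinates are positive on
one diagonal and negative on the other. So harmlessness is preserved by projective maps that keep
the tetrahedron and the point finite.

In the coordinates of Table~\ref{tab:points}, the function $108\xi_1+104\xi_2+89\xi_3$ equals $3612$
at $a_0,a_4,N$, and is at most $3337$ at the other points $a_k,b_k,v_k,-N$. Hence
$\Delta=\{a_0,a_4,N\}$ is a facet of both $\conv V$ and $\conv P$. After applying an affine map close
to the identity to $P$, we may assume that these three points are the same in $V$ and in $P$.

Let $m=\lfloor(n-4)/132\rfloor$, and let $Q$ be a simplicial $3$-polytope with $n-131m\ge m+4$
vertices. On $m$ of its facets, erect pyramids so low that all edges of $Q$ remain edges of the
resulting convex polytope. As in the usual connected sum of polytopes~\cite{Zi95}, choose projective
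maps $\psi_1,\dots,\psi_m$, finite on $\conv V$, such that $\psi_j$ takes $\Delta$ to the base of
the $j$th pyramid and $V\setminus\Delta$ into the interior of that pyramid.

Let $X_j$ consist of the vertices of $Q$ outside the $j$th base and the points of
$\psi_i(V\setminus\Delta)$ for $i\ne j$. No point $x\in X_j$ lies in the plane of the $j$th base.
Composing $\psi_j$ with affine maps that fix this plane pointwise therefore moves $\psi_j^{-1}(x)$
through an open set. So for generic $\psi_1,\dots,\psi_m$, all points of the sets $\psi_j^{-1}(X_j)$
are finite and off the critical planes. Apply $(*)$ to a small compact neighborhood of these points.

The union of $Q$ and the polytopes $\psi_j(\conv P)$ is a simplicial convex polytope with $n$
vertices, since each attached piece lies in its pyramid. Each of the $m$ copies of the family of
slivers is locked in this whole vertex set. Triangulate $Q$ as a cone. Triangulate each attached
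piece either by the copy of $\T$ or as a cone. These $m$ independent choices give $2^m$
triangulations, which survive a small perturbation into general position. For any two of them, some
locked family is contained in one and not in the other. By Lemma~\ref{lem:lock} they lie in different
components, and Theorem~\ref{thm:many} follows. \qed

\section{Construction in higher dimensions}\label{sec:higher}

By $(*)$, we may assume that some interior point $o$ of $\conv P$ is harmless for all slivers. Let
$k=d-3$, and let $e_0,\dots,e_k$ be the vertices of a simplex in $\R^k$ with barycenter $0$. Identify
$P$ with $P\times\{0\}\subset\R^3\times\R^k$, and add the points $f_j=(o,e_j)$. These $d+132$ points
are the vertices of a simplicial polytope, the free sum of $\conv P$ and the simplex. Each
triangulation of $P$ gives a triangulation of this polytope: join every tetrahedron to every set of
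$k$ of the points $f_j$. These triangulations survive a small perturbation into general position.

Let $\Phi=\{f_1,\dots,f_k\}$. Consider a triangulation that contains $S\cup\Phi$ for every sliver $S$
of the locked family. Suppose that a flip on $Z=S\cup\Phi\cup\{x\}$ removes one of these simplices, so
that $x\in Z^+$. Before the perturbation, the affine dependence of $Z$ has the same coefficients on
$S$ as that of $S\cup\{x\}$ if $x\in P$, and as that of $S\cup\{o\}$ if $x=f_0$. These coefficients
are nonzero, so they keep their signs. Hence one diagonal $e$ of $S$ lies in $Z^-$ and the other in
$Z^+$, and $Z^-\subseteq e\cup\Phi$.

For the sliver $S'$ given by (L2), the simplex $S'\cup\Phi$ contains $Z^-$, so it is a subset of $Z$.
This is impossible, since $|S\cup S'|=6$ and $|Z\setminus\Phi|=5$. Thus no flip removes any of the
simplices $S\cup\Phi$. The triangulations that come from $\T$ and from a cone therefore lie in
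different components, and Theorem~\ref{thm:higher} follows. \qed

\end{document}
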